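\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}

\title{\bf Improved Coloring Heuristics for Unit Disk Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A unit disk graph records which pairs in a family of equal disks meet.
We give a deterministic polynomial time heuristic that colors such a graph
with at most $7/4$ times the optimal number of colors.
Its asymptotic guarantee can be brought arbitrarily close to $1+\ln 2<1.694$.
The heuristic reads only the graph. The best previous guarantee, $2.0483$,
requires both randomization and the positions of the disks.
We also prove $\chi\le(1+2/\sqrt3+o(1))\,\omega$, which lowers the constant $3$
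in the classical bound to less than $2.155$.
Finally, we refute two natural strengthenings of these results.
The ratio $\chi/\omega$ can approach $20/13>3/2$, and there is no asymptotic
approximation scheme unless ${\bf P}={\bf NP}$.
\end{abstract}

\section{Introduction and summary of results}

Coloring a unit disk graph is the basic model for giving frequencies to
transmitters of equal range. The problem is NP-hard even for three colors
\cite{CCJ90}, so no performance guarantee below $4/3$ is possible unless
${\bf P}={\bf NP}$.
Marathe, Breu, Hunt, Ravi and Rosenkrantz \cite{MBH95} obtained constant
guarantees for several problems on these graphs, using heuristics that do not
look at the disks. Their guarantee for coloring is $3$. It corresponds to the
inequality $\chi\le3\omega-2$ between the chromatic number and the clique
number; see also \cite{Pee91,GSW98}.
Independent set, vertex cover and dominating set were soon given
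approximation schemes. For coloring, the factor $3$ stood until the recent work
of da Fonseca and Dutta \cite{FD26}.

We list our results, with the closest earlier work in parentheses.
The fractional chromatic number is denoted by $\chi_f$.

\begin{enumerate}
\item
There is a deterministic polynomial time coloring heuristic with a performance
guarantee of $7/4$ (Theorem~\ref{th:main}).
For each fixed $\eps>0$, there is one that uses at most
$(1+\ln2+\eps)\chi_f+O(1)$ colors (Theorem~\ref{th:round}).
Neither needs a geometric representation.
(With a representation, the randomized algorithms of \cite{FD26} use
$2.0483\chi$ and $2.0483\chi_f+O(1)$ colors. Without one, we know of no earlier
guarantee below $3$.)

\item
Every unit disk graph satisfies $\chi\le(1+2/\sqrt3+o(1))\,\omega$ as
$\omega\to\infty$ (Theorem~\ref{th:strip}).
(Gerke and McDiarmid \cite{GM01} obtained this constant for $\chi_f$.
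Lowering the constant $3$ for $\chi$ is described as a longstanding open problem
in \cite{EJM,FD26}.)

\item
There are unit disk graphs with $\omega$ arbitrarily large and
$\chi\ge\chi_f\ge\frac{20}{13}\omega-3$ (Theorem~\ref{th:lower}).
(The previous lower bound on the constant was $3/2$ \cite{MPW98}.
Bruhn \cite{Bru13} showed that $3/2$ is the right constant when the independence
number is two.)

\item
For some $c>0$, no polynomial time algorithm always uses at most $(1+c)\chi+O(1)$
colors, unless ${\bf P}={\bf NP}$. Unconditionally, $\chi/\chi_f$ need not tend
to $1$ as $\chi_f$ grows (Theorem~\ref{th:hard}).
(Both points answer questions raised in \cite{FD26}.)
\end{enumerate}

As in \cite{FD26}, we treat small and large clique numbers separately.
In the large case we also begin, as they do, by sampling from a fractional
coloring, following the scheme of \cite{BCS09}. The difference lies in the
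treatment of the vertices that the sample misses. We cut the independent sets of
the fractional coloring apart and reassemble them so that they cover only such
vertices. The geometry allows this, provided that certain pairs of vertices are
kept together, and we choose those pairs by a matching.
Matchings play a related role in work of Kahn and Kayll \cite{KK97} on
hypergraph covers.

Section 2 fixes terminology, and Section 3 contains the structural lemmas.
The upper bounds are proved in Section 4 and the lower bounds in Section 5.
Section 6 states what remains open.

\section{Definitions}

We work in the proximity model. A {\bf unit disk graph} $G(V,E)$ has a finite set
of $n$ points in the plane as its vertices, and two points are adjacent when their
distance is at most $1$. Another threshold, or a strict inequality, defines the
same class. After shrinking and perturbing the point set, we may assume that it is
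in general position: coordinates are distinct, no three points are collinear, and
no three edges cross at one point.

A {\bf fractional coloring} gives nonnegative weights to independent sets so that
each vertex is covered with total weight at least $1$. The least possible total
weight is $\chi_f$. Thus $\omega\le\chi_f\le\chi$, and $\chi_f\ge n/\alpha$, where
$\alpha$ is the independence number.
A coloring heuristic has {\bf performance guarantee} $\rho$ if it never uses more
than $\rho\chi$ colors.

We write $\dist$ for distance in the graph and $|\cdot|$ for Euclidean length.
The symbol $[P]$ is $1$ if the statement $P$ is true and $0$ otherwise.
A {\bf coin} is a $0/1$ random variable with rational bias, and different coins are
independent. Hidden constants may depend on the fixed parameters $\eps$ and
$\Delta_0$ below, but never on the graph.

\section{Structural properties of unit disk graphs}

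Our first lemma collects standard facts. The planarity argument in it is from
\cite{Bre96}.

\begin{lemma}\label{lem:basic}
Let $G$ be a unit disk graph.
\begin{enumerate}
\item[(a)] A unit square contains at most $4\omega$ vertices. Hence all degrees are
less than $16\omega$.
\item[(b)] An independent set in a disk of radius $R$ has at most $(2R+1)^2$ vertices.
\item[(c)] If two edges cross, one of their four ends is adjacent to the other three.
\item[(d)] If $G$ is $\sigma$-colorable, its average degree is at most $4(\sigma-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), the vertices in a square of side $1/2$ form a clique.
For (b), compare areas using disks of radius $1/2$.
If $ab$ crosses $cd$, then $|a-c|+|b-d|\le2$ and $|a-d|+|b-c|\le2$.
So one of $ac,bd$ is an edge, and so is one of $ad,bc$. This gives (c).
By (c), any two color classes induce a planar bipartite graph, which has at most
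twice as many edges as vertices. Summing over all pairs of classes gives (d).
\end{proof}

The next two lemmas let us use the shifting technique \cite{Bak94,HM85} without
knowing coordinates.

\begin{lemma}\label{lem:tw}
Let $G$ be a connected unit disk graph whose maximum degree is at most a constant
$\Delta_0$. Any $T$ consecutive layers of a breadth-first search induce a graph
of treewidth $O(T)$.
\end{lemma}

\begin{proof}
Let $B$ be induced by layers $a,\dots,a+T-1$, and delete all later layers.
Draw the edges as segments and turn the crossings into vertices.
By Lemma~\ref{lem:basic}(a), each edge is crossed $O(1)$ times.
If $a\ge3$, contract the drawing of the connected subgraph induced by layers
$0,\dots,a-3$ to one vertex. By Lemma~\ref{lem:basic}(c), this does not affect
the drawing of $B$.

The resulting planar graph has radius $O(T)$. A planar graph of radius $\rho$ has
treewidth at most $3\rho+1$ \cite{RS84}. Take such a tree decomposition, restrict
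it to the drawing of $B$, and replace each crossing by the at most four ends of
the edges of $B$ through it. This is a tree decomposition of $B$ of width $O(T)$.
\end{proof}

\begin{lemma}\label{lem:pieces}
For each $\eps>0$ there are constants $m$ and $R$ with the following property.
Given a unit disk graph without a representation, one can find in polynomial time
$m$ families of vertex sets, called {\bf pieces}, such that
\begin{enumerate}
\item[(a)] the pieces of one family are disjoint and no edge joins two of them;
\item[(b)] each piece lies in a disk of radius $R$;
\item[(c)] each vertex is covered by at least $(1-\eps)m$ of the families.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the random partition of \cite{CKR04}. Call the members of a maximal
independent set centers. Label the centers greedily so that two centers within
graph distance $2R+2$ get different labels. By Lemma~\ref{lem:basic}(b),
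$K=(4R+5)^2$ labels suffice.

Each ordering of the labels, together with a radius $\rho\in\{1,\dots,R\}$, defines
one family; thus $m=R\cdot K!$. Every vertex joins the center with the earliest
label among those within graph distance $\rho$. It is then dropped if one of its
neighbors joined a different center. The remaining vertices of each center form a
piece. Properties (a) and (b) are clear.

For (c), choose the family uniformly at random and fix a vertex $v$.
List the centers within graph distance $R+1$ of $v$ as $x_1,x_2,\dots$, in order of
distance. There are at most $(2R+3)^2$ of them.
Let $x_i$ have the earliest label among those within distance $\rho+1$.
If $\dist(v,x_i)\le\rho-1$, then $v$ and all its neighbors join $x_i$.
So $v$ is dropped only if, for some $i$, the label of $x_i$ precedes those of
$x_1,\dots,x_{i-1}$ and $\dist(v,x_i)\in\{\rho,\rho+1\}$.
The probability of this is at most $\sum_i 2/(Ri)=O((\log R)/R)$, which is below
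$\eps$ for large $R$.
\end{proof}

We now describe how independent sets can be reassembled.
An {\bf array} of length $N\ge2$ is a sequence of pairwise disjoint independent
sets $\{v^1_t,\dots,v^s_t\}$, $1\le t\le N$, called its {\bf columns}, for which
there is a digraph $D$ on the {\bf rows} $1,\dots,s$ satisfying
\[
 v^i_t\mbox{ is adjacent to }v^j_{t'}\iff i\to j\mbox{ in }D
 \qquad(i\ne j,\ t>t').
\]
Rows $i$ and $j$ are {\bf partners} if both $i\to j$ and $j\to i$.
All other arcs are {\bf simple}.
A set $J$ of rows is {\bf admissible} if its members can be given {\bf heights}
$h(i)\in\{1,\dots,|J|\}$ such that $h(i)<h(j)$ for each simple arc $i\to j$ in $J$,
and two rows of $J$ have equal height exactly when they are partners.

\begin{lemma}\label{lem:mix}
Let $J$ be admissible. For some or all $i\in J$ choose a column $t_i$, so that rows
of equal height get the same column and higher rows get later columns.
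Then the vertices $v^i_{t_i}$ form an independent set.
\end{lemma}

\begin{proof}
Vertices of one column are nonadjacent. If $h(i)<h(j)$, then $t_j>t_i$ and there is
no arc $j\to i$.
\end{proof}

The following lemma is the geometric basis of our main heuristic.

\begin{lemma}\label{lem:split}
For each $R$ there is an $N_0$ such that the following holds for every array of
length at least $N_0$ lying in a disk of radius $R$.
Each row has at most one partner. Moreover, there is a random partition of the rows
into two admissible sets (possibly empty) in which any two partners lie in the same
set with probability at most $1/3$.
\end{lemma}

\begin{proof}
The conclusion depends only on $D$, and by Lemma~\ref{lem:basic}(b) there are
finitely many possible digraphs. It therefore suffices to treat a digraph $D$ that
occurs for arbitrarily long arrays in a fixed disk of radius $R$.

Fix $\eta>0$. Cut the disk into finitely many cells of diameter at most $\eta$, and
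the circle of directions into finitely many arcs of length at most $\eta$.
In a long array, color each pair of columns $t<t'$ by recording, for every row $i$,
the cells of $v^i_t$ and $v^i_{t'}$ and the arc containing the direction of
$v^i_{t'}-v^i_t$. Ramsey's theorem gives a monochromatic triple of columns, which
we renumber $1,2,3$. In each row $i$ the three points are within $\eta$ of each
other. Also, the unit vectors $a_i$ and $b_i$ along $v^i_3-v^i_2$ and
$v^i_2-v^i_1$ make an angle of at most $\eta$.

If $i\to j$, then $v^j_2$ is closer to $v^i_3$ than to $v^i_2$.
If $j\to i$, then it is closer to $v^i_1$ than to $v^i_2$. Hence
\begin{equation}\label{eq:sides}
 i\to j\ \Longrightarrow\ a_i\cdot(v^j_2-v^i_2)>0,\qquad
 j\to i\ \Longrightarrow\ b_i\cdot(v^j_2-v^i_2)<0 .
\end{equation}
Let $\eta\to0$ along a sequence for which each $v^i_2$ converges to a point $p_i$,
and $a_i,b_i$ converge to a unit vector $\tau_i$.
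Then $|p_i-p_j|\ge1$ for $i\ne j$, with equality if an arc joins $i$ and $j$.
So the directions from $p_i$ to its neighbors in $D$ are at least $60^\circ$ apart.
By (\ref{eq:sides}), $\tau_i\cdot(p_j-p_i)$ is nonnegative if $i\to j$ and
nonpositive if $j\to i$.
The directions satisfying both inequalities of (\ref{eq:sides}) lie in an arc of
length at most $\eta$. Two partners of $i$ would thus have the same direction in
the limit, which is impossible. This proves the first assertion.

Choose a unit vector $\theta$ uniformly at random, and process the rows in
increasing order of $\theta\cdot p_i$. Almost surely there are no ties.
The earlier neighbors of $i$ then lie in an open half-plane bounded by a line
through $p_i$, so there are at most three of them. We place $i$ as follows.
\begin{enumerate}
\item[(i)] Suppose that $i$ has an earlier partner, and that its other earlier
neighbors (if any) are all in-neighbors or all out-neighbors.
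Put $i$ in the set that does not contain the partner.
\item[(ii)] Otherwise put $i$ in a set containing at most one of its earlier neighbors.
\end{enumerate}
In both cases, the earlier neighbors of $i$ in its own set are all joined to $i$ by
simple incoming arcs, or all by simple outgoing arcs, or consist of the partner
alone. Accordingly, give $i$ a new greatest height, a new least height, or the
height of its partner. After the heights are renumbered, this shows that both sets
are admissible.

Suppose that $i$ is placed with its earlier partner $j$. Then rule (i) did not
apply, so $i$ also has an earlier in-neighbor $x\ne j$ and an earlier out-neighbor
$z\ne j$. Neither $p_x$ nor $p_z$ is on the line $p_ip_j$, because the three
directions are distinct and lie in an open half-plane.
Since $\tau_i$ is perpendicular to this line, $p_x$ and $p_z$ are on opposite sides
of it. So the direction $p_j-p_i$ is the middle one of the three, and it is within
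$30^\circ$ of $-\theta$. This has probability $1/6$.
The case in which $j$ comes after $i$ contributes at most another $1/6$.
\end{proof}

\section{Coloring algorithms}

\subsection{Two rounding lemmas}

We need the following form of the Beck--Fiala theorem.

\begin{theorem}[\cite{BF81,KLR87}]\label{th:bf}
Let $A$ be a rational matrix in which the absolute values in each column sum to at
most $t$, and let $x$ be a rational vector. In polynomial time one can round every
entry of $x$ up or down to an integer so that no entry of $Ax$ changes by more than $t$.
\end{theorem}

It allows us to replace a local random experiment by a deterministic choice.

\begin{lemma}\label{lem:derand}
Fix $t$. Consider a finite set of coins and a finite list of functions of them,
called terms, with rational values in $[-1,1]$. Suppose that each term depends on
at most $t$ coins and each coin affects at most $t$ terms.
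Let the terms be partitioned into groups. Then one can find, in polynomial time, an
outcome of the coins for which the sum of every group is within $2t^3$ of its
expectation.
\end{lemma}

\begin{proof}
Split the coins greedily into $t^2$ classes so that no term depends on two coins of
one class. We fix the classes one at a time.
Given the coins already fixed, the expectation of each term is an affine function
of the bias of at most one coin of the current class, with slope in $[-2,2]$.
So the expected group sums are affine functions of these biases, and
Theorem~\ref{th:bf} applies with the bound $2t$.
Rounding the biases to $0$ or $1$ fixes the class and changes each expected sum by
at most $2t$.
\end{proof}

A random choice among boundedly many options can be made with boundedly many coins.
Also, the probability of an event that depends on boundedly many coins can be
computed exactly. We use both facts without further comment.

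The second lemma merges matchings at random, in the manner of \cite{CVZ11}.

\begin{lemma}\label{lem:match}
Fix an integer $q$ and $\gamma\in(0,1)$. Let the edges of a multigraph be
partitioned into matchings $M_1,\dots,M_q$. Using $2q$ coins per edge, one can
generate a random matching $M$ such that
\[
 (1-\gamma)/q\le\Pr[e\in M]\le 1/q\quad\mbox{for every edge }e .
\]
Whether $e\in M$ depends only on the coins within a distance of $e$ that is bounded
in terms of $q$ and $\gamma$.
\end{lemma}

\begin{proof}
Choose a rational $\lambda>0$ and an integer $\ell$ with
$\lambda+(\ell+1)(1-\lambda)^{\ell+1}\le\gamma/q$.
Start with $M=\emptyset$ and do the following for $i=1,\dots,q$.
The set $M\cup M_i$ is a union of disjoint paths and cycles.
Delete each of its edges with probability $\lambda$, and then delete all components
that still have more than $\ell$ edges.
In each remaining component, keep the edges of $M_i$ with probability $1/i$, and
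keep the edges of $M$ otherwise. This choice uses a coin of the component's first
edge in some fixed order. The kept edges form the new matching $M$.

An edge lies in at most $\ell+1$ runs of $\ell+1$ consecutive edges. So, whatever
happened before, the deletions of one round remove it with probability at most
$\gamma/q$. Since $\frac1i\prod_{j=i+1}^q(1-\frac1j)=\frac1q$, an edge of $M_i$
ends up in $M$ with probability between $(1-\gamma/q)^q/q$ and $1/q$.
Each round increases the range of dependence by at most $\ell+1$.
\end{proof}

\subsection{Graphs of bounded degree}

Let $G$ be connected, with maximum degree at most a constant $\Delta_0$.
Heuristic BAND, shown in Figure~\ref{fig:band}, colors overlapping bands of
breadth-first layers optimally, using two palettes alternately.
The palettes share a quarter of their colors, and the resulting conflicts are
repaired inside the overlaps.
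Overlapping geometric slabs are used for unit squares in \cite{FD26}, and the
levels of Step 4(b) are those of \cite{BE10}.

\begin{figure}[ht]
\hrule\smallskip
\begin{enumerate}
\item Put $\lambda=\lceil(\Delta_0+1)\ln n\rceil+1$ and $T=2\lambda+2$.
Let $d(v)$ be the graph distance of $v$ from a fixed root.
For $i\ge0$ let $B_i=\{v:|d(v)-iT|<T\}$.
\item Compute the largest chromatic number $k$ of a band $B_i$, and put
$\sigma=\lceil k/4\rceil$. Let $P_i=\{1,\dots,k\}$ for even $i$, and
$P_i=\{k-\sigma+1,\dots,2k-\sigma\}$ for odd $i$.
\item Find a coloring $c_i$ of each $B_i$ from the palette $P_i$.
Give each $v$ with $d(v)=iT$ the color $c_i(v)$.
\item For each $i$, color $Z_i=\{v:iT<d(v)<(i+1)T\}$ as follows.
\begin{enumerate}
\item Let $H_i$ be induced by the vertices $v\in Z_i$ with $c_{i+1}(v)\in P_i$.
Give every other $v\in Z_i$ the color $c_{i+1}(v)$.
\item In rounds $1,2,\dots$, remove from a copy of $H_i$ all vertices of current
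degree less than $k$. The level $\ell(v)$ is the round in which $v$ is removed.
\item Give $v\in H_i$ the color $c_i(v)$ if $d(v)-iT\le\ell(v)$, and the color
$c_{i+1}(v)$ if $(i+1)T-d(v)\le\ell(v)$.
\item Color the rest of $H_i$ greedily from $P_i$, in order of decreasing level.
\end{enumerate}
\end{enumerate}
\hrule
\caption{Heuristic BAND}\label{fig:band}
\end{figure}

\begin{theorem}\label{th:band}
For fixed $\Delta_0$, Heuristic BAND runs in polynomial time and produces a proper
coloring with at most $\frac74\chi(G)$ colors.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:tw}, each band has treewidth $w=O(\log n)$.
A tree decomposition of width $O(w)$ can be found in time $2^{O(w)}n^{O(1)}$
\cite{RS95}. As $k\le\Delta_0+1$, dynamic programming colors the bands optimally
in polynomial time. The two palettes contain $2k-\sigma\le\frac74k\le\frac74\chi(G)$
colors in all.

The graph $H_i$ is $\sigma$-colored by $c_{i+1}$. By Lemma~\ref{lem:basic}(d), each
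of its induced subgraphs has average degree at most $4(\sigma-1)\le k-1$.
So every round of Step 4(b) removes at least a $1/k$ fraction of the remaining
vertices, and all levels are at most $\lambda$.
By the choice of $T$, the two sets colored in Step 4(c) are disjoint and no edge
joins them.

Let $v$ be colored in Step 4(d). If a neighbor $u$ received $c_i(u)$ in Step 4(c), then
\[
 \ell(v)<d(v)-iT\le d(u)-iT+1\le\ell(u)+1,
\]
so $\ell(u)\ge\ell(v)$. The same holds, symmetrically, if $u$ received $c_{i+1}(u)$
in that step. Thus all previously colored neighbors of $v$ in $H_i$ have level at
least $\ell(v)$. There are fewer than $k$ such neighbors, so Step 4(d) succeeds.

All of $H_i$ is colored from $P_i$, and the rest of $Z_i$ is colored outside $P_i$.
Hence $Z_i$ is properly colored. A vertex in the first layer of $Z_i$ either follows
$c_i$ or has a color outside $P_i$. A vertex in the last layer follows $c_{i+1}$.
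So the edges leaving $Z_i$ are properly colored as well.
\end{proof}

\subsection{Rounding a fractional coloring}

Heuristic ROUND is outlined in Figure~\ref{fig:round}. Its cost can be explained
as follows. About $(\ln2)\chi_f$ sampled independent sets cover half of the vertices.
Splitting every array in two by Lemma~\ref{lem:split} doubles the weight of the
fractional coloring. In return, Lemma~\ref{lem:mix} lets us spend this weight only
on the uncovered half, at a cost of about $2\cdot\frac12\chi_f$ further colors.

\begin{figure}[ht]
\hrule\smallskip
\begin{enumerate}
\item Compute the $m$ families of pieces of Lemma~\ref{lem:pieces}.
\item Turn optimal fractional colorings of the pieces into a list of independent
sets (columns) that covers every vertex exactly $d$ times.
\item In each piece, group all but $O(1)$ of the columns into arrays of length $L^2$.
\item Select some columns. Assign each vertex outside the selected columns to a
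column containing it and to an admissible set containing its row.
\item Form color classes in each piece. Use one palette for each family.
\end{enumerate}
\hrule
\caption{Heuristic ROUND}\label{fig:round}
\end{figure}

\begin{theorem}\label{th:round}
For every fixed $\eps>0$, Heuristic ROUND can be implemented deterministically in
polynomial time, without a geometric representation, so that it uses at most
$(1+\ln2+\eps)\chi_f(G)+O(1)$ colors.
\end{theorem}

\begin{proof}
We may assume that $\eps<1/10$ is rational. It suffices to obtain the factor
$(1+\ln2+5\eps)/(1-2\eps)$.

\medskip\noindent{\bf Steps 1 and 2.}
Take $m$ and $R$ from Lemma~\ref{lem:pieces}. Put
\[
 r=(2R+1)^2,\qquad Q=\lceil(r+1)/\eps\rceil,\qquad d=\lceil(1-2\eps)mQ\rceil .
\]
Independent sets of a piece have size at most $r$, so an optimal fractional coloring
of the piece is given by a linear program of polynomial size.
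Multiply its weights by $Q$ and round them by Theorem~\ref{th:bf}, using one row for
each vertex and one for the total weight. We obtain a list of at most
\[
 b=Q\chi_f(G)+r+1
\]
independent sets, which covers each vertex of the piece at least $Q-r-1$ times.
Over all pieces, each vertex is covered at least $(1-\eps)m(Q-r-1)\ge(1-2\eps)mQ$
times. Remove vertices from sets until every vertex is covered exactly $d$ times.
The nonempty sets are the columns. Each column belongs to one piece of one family,
and repeated sets count as different columns.

\medskip\noindent{\bf Step 3.}
Let $L$ be a constant, chosen in Step 5, with $L^2\ge N_0$.
Number the vertices of each column arbitrarily.
A column meets at most $rd$ others, so a large collection of columns contains many
disjoint columns of equal size. Between two of these there are at most $2^{r^2}$
adjacency patterns. By Ramsey's theorem, every collection larger than some constant
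therefore contains an array of length $L^2$.
In each piece, extract such arrays by exhaustive search until none is left.
The $O(1)$ remaining columns of the piece are called {\em loose}.

For each array, Lemma~\ref{lem:split} shows that its admissible sets can be given
weights $w_J\ge0$ with
\begin{equation}\label{eq:w}
 \sum_J w_J=2,\qquad \sum_{J\ni i}w_J=1\ \mbox{ for all rows }i,\qquad
 \pi_{ij}:=\sum_{J\ni i,j}w_J\le\frac13\ \mbox{ for all partners }i,j.
\end{equation}
Indeed, $w_J$ can be the expected number of sides of the partition that equal $J$.
The algorithm finds a rational solution of (\ref{eq:w}), which is a system of
constant size. A loose column is treated as having no partners and a single set
$J$, consisting of all its rows, with $w_J=1$.

\medskip\noindent{\bf Step 4.}
We first describe a random experiment.
Choose a rational $p\in(0,1)$ such that $u=(1-p)^d$ lies in
$[\frac12+\eps,\frac12+2\eps]$. Then $pd\le\ln2$ and $2(1-\eps)u\ge1$.
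Select each column independently with probability $p$, and let $U$ be the set of
vertices in no selected column. A given vertex is in $U$ with probability $u$.
Two given vertices are both in $U$ with probability at least $u^2$.

An {\em option} of a vertex $v$ is a pair $(I,J)$, where $I$ is a column containing
$v$ and $J$ contains the row of $v$ in $I$. By (\ref{eq:w}), the weights $w_J$ of
the options of $v$ sum to $d$. We assign each $v\in U$ to one of its options so that
\begin{enumerate}
\item[(A)] $v$ is assigned to $(I,J)$ with probability exactly $uw_J/d$;
\item[(B)] if $J$ contains two partners, then the two corresponding vertices of $I$
are assigned to $(I,J)$ together or not at all.
\end{enumerate}

To do this, form a multigraph on $V$ with one edge for each column $I$ and each pair
$i,j$ of partner rows. The edge joins the vertices of $I$ in these rows.
Since a row has at most one partner, all degrees are at most $d$.
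By Shannon's theorem \cite{Sha49}, whose proof is a polynomial time algorithm, the
edges split into $\lfloor3d/2\rfloor$ matchings.
Generate $M$ by Lemma~\ref{lem:match} with $\gamma=\eps$, independently of $U$.

Let $e$ be the edge of $I,i,j$. The probability that $e\in M$ and both its ends are
in $U$ is at least
\[
 (1-\eps)\frac{2}{3d}\,u^2\ \ge\ \frac{u}{3d}\ \ge\ \frac{u\pi_{ij}}{d}.
\]
When this event occurs, we make a further random choice. We either do nothing, or
assign both ends to one option $(I,J)$ with $i,j\in J$. By the inequality, the
choice can be made so that each such option has overall probability $uw_J/d$.
No vertex is assigned twice, since $M$ is a matching.

The options of $v$ not yet treated are those in which $J$ contains no partner of the
row of $v$. The probability that $v$ is in $U$ and still unassigned equals the sum
of $uw_J/d$ over these options. In that event we choose one of them with probability
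proportional to $w_J$. This establishes (A) and (B).

We now remove the randomness. Divide each array into $L$ {\em blocks} of $L$
consecutive columns. A {\em unit} of $J$ is the set of rows of one height; it is a
single row or a pair of partners. Consider the following sums of indicator variables.
\begin{itemize}
\item For each piece, the number of selected columns. Its expectation is at most $pb$.
\item For each array, admissible set $J$, unit of $J$ and block, the number of
columns $I$ of the block whose vertices in that unit are assigned to $(I,J)$.
Its expectation is $Luw_J/d$.
\end{itemize}
Columns have at most $r$ vertices, each vertex is in $d$ columns, and each vertex
has at most $d2^r$ options. Together with the locality in Lemma~\ref{lem:match},
this shows that Lemma~\ref{lem:derand} applies with $t$ depending only on $\eps$,
and not on $L$. We thus find an outcome in which none of these sums exceeds its
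expectation by more than a constant $C$ that is independent of $L$.

\medskip\noindent{\bf Step 5.}
Each selected column and each loose column becomes a color class.
It remains to cover the vertices assigned to columns of arrays.

Fix an array, an admissible set $J$, and an integer $a$ with $-r<a<L$.
For each unit of $J$, of height $h$ say, consider block number $a+h$, if it exists.
List the single vertices or pairs of this unit and block that are assigned to $J$,
each with its own column. Every list has at most $Luw_J/d+C$ entries.
By Lemma~\ref{lem:mix}, the first entries of the lists together form an independent
set. So do the second entries, and so on. These sets become color classes.

As $J$ and $a$ vary, all vertices assigned to the array are covered.
By (\ref{eq:w}), the number of classes used for the array is at most
\[
 (L+r)\left(\frac{2uL}{d}+2^rC\right)\le\frac{(2u+\eps)L^2}{d},
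\]
where we choose $L$ large enough for the inequality to hold.
A piece has at most $b/L^2$ arrays. So its total number of classes is at most
\[
 pb+(2u+\eps)\frac bd+O(1)\le(1+\ln2+5\eps)\frac bd+O(1).
\]
Pieces of the same family can use the same colors, and a vertex in several classes
takes any one of their colors. Since $mb/d\le\chi_f(G)/(1-2\eps)+O(1)$, the
theorem follows.
\end{proof}

Combining the two heuristics gives our main result.

\begin{theorem}\label{th:main}
There is a deterministic polynomial time algorithm which, given a unit disk graph
$G$ without a geometric representation, colors $G$ with at most $\frac74\chi(G)$
colors.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{th:round} with a fixed $\eps\le1/20$, so that $1+\ln2+\eps<7/4$.
Then ROUND uses at most $\frac74\chi(G)$ colors whenever $\chi(G)$ exceeds some
constant $k_0$. By Lemma~\ref{lem:basic}(a), this is so if the maximum degree
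exceeds $\Delta_0=16k_0$. Otherwise, run BAND on each component.
\end{proof}

\subsection{Coloring in terms of the clique number}

In a strip of height $\sqrt3/2$, the nonadjacent pairs form a partial order
\cite{GSW98}. Gerke and McDiarmid \cite{GM01} bound $\chi_f$ by averaging over
shifted systems of such strips. To get an ordinary coloring, we must commit each
vertex to one shift in such a way that the clique number is divided evenly.
Independent choices fail to do this. For example, the complement of a perfect
matching is a unit disk graph, and a random half of it retains about three quarters
of its clique number. We show that it suffices to coordinate the choices along a
suitable matching.

\begin{theorem}\label{th:strip}
For every $\eps>0$ there is a constant $C_\eps$ such that every unit disk graph
satisfies
\[
 \chi\le\left(1+\frac2{\sqrt3}+\eps\right)\omega+C_\eps .
\]
\end{theorem}

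\begin{proof}
We choose a large integer $q$, then a small $\gamma>0$, and then a large integer $L$.

\medskip\noindent{\bf Strips.}
Put $\eta=\sqrt3/(2q)$. For each integer $j$, strip $j$ is the region
$j\eta\le y<(j+q)\eta$. Every vertex lies in exactly $q$ strips.
For vertices of one strip, write $u\prec v$ if they are nonadjacent and $x(u)<x(v)$.
In that case $x(v)-x(u)>1/2$, so $\prec$ is transitive.
Its chains are the independent sets and its antichains are the cliques.
By Dilworth's theorem, any set of vertices in a strip has chromatic number equal to
its clique number.

Let $g=q+\lceil2q/\sqrt3\,\rceil$. There are no edges between strips whose numbers
differ by at least $g$. We shall assign each vertex to one of its strips.
If the set $S_j$ assigned to strip $j$ has clique number at most $w$ for every $j$,
then $gw$ colors suffice.

\medskip\noindent{\bf Convex sequences.}
A {\em left sequence} consists of $L^2$ vertices, ordered by $y$-coordinate, such
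that each lies to the left of every segment joining a lower member to a higher one.
{\em Right sequences} are defined symmetrically.
By the cups and caps theorem \cite{ES35}, any $4^{L^2}$ points in general position
contain a left or a right sequence.
In each square of the integer grid, extract disjoint sequences for as long as
possible. The leftover vertices induce a graph of bounded degree. We color them with
$O(1)$ separate colors and delete them.
Every remaining vertex is now a {\em left vertex} or a {\em right vertex}, according
to its sequence. Divide each sequence into $L$ blocks of $L$ consecutive vertices.

\medskip\noindent{\bf Claim 1:}
Let $u,v_1,v_2,v_3$ lie in one strip, where $v_1,v_2,v_3$ occur in this order in a
sequence. If it is a left sequence and $u\prec v_2$, then $u\prec v_1$ or
$u\prec v_3$. If it is a right sequence and $v_2\prec u$, then $v_1\prec u$ or
$v_3\prec u$.

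\smallskip
To see this, slide the disk of radius $1$ about $u$ horizontally to the left, and
let $F$ be the region swept out. A vertex $v$ of the strip lies in $F$ exactly when
$u\not\prec v$. The region $F$ is convex and closed under leftward motion.
So, for a left sequence, it contains $v_2$ whenever it contains $v_1$ and $v_3$.
The second assertion is the mirror image of the first.

\medskip\noindent{\bf The assignment.}
Partition the vertices of each strip into at most $\omega$ chains.
A {\em link} of the strip is a pair $u\prec v$ of consecutive vertices of a chain.
The link is {\em anchored at $v$} if $v$ is a left vertex.
It is {\em anchored at $u$} if both ends are right vertices.
Otherwise $u$ is a left vertex and $v$ is a right vertex, and the link is {\em rigid}.

A vertex is in at most one rigid link of each strip. Hence the rigid links of all
strips form a bipartite multigraph with degrees at most $q$.
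By K\H{o}nig's theorem, its edges split into $q$ matchings.
Let $M$ be the random matching of Lemma~\ref{lem:match}, and assign both ends of
each link in $M$ to the strip of that link.
This sends $v$ to strip $j$ with some probability $\mu(v,j)\le1/q$.
If $v$ is unmatched, assign it to one of its strips $j$ with probability
proportional to $1/q-\mu(v,j)$. Now $\Pr[v\in S_j]=1/q$ for each strip $j$
containing $v$.

For integers $j$ and $a$, the vertices of strip $j$ with $a\le x<a+2$ form a
{\em window} $Z$. Every clique of the strip lies in a window, and every vertex lies
in $2q$ windows. A window meets at most four grid squares. So it has at most
$16\omega$ vertices and meets at most $16\omega/L^2$ sequences.
The links of $Z$ are the links of strip $j$ with both ends in $Z$.
For such a link $e=(u,v)$, put
\[
 f(e)=[v\in S_j]-[u\in S_j].
\]
The expectation of $f(e)$ is $0$. If $e$ is rigid, then $f(e)=1$ requires $v\in S_j$
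and $e\notin M$, which has probability at most $\gamma/q$.

By Lemma~\ref{lem:derand}, there is an assignment with the following properties for
every window $Z$. Here $C$ depends on $q$ and $\gamma$, but not on $L$.
\begin{enumerate}
\item[(a)] Of the at most $\omega$ vertices of $Z$ that have no incoming link of $Z$,
at most $\omega/q+C$ are in $S_j$.
\item[(b)] At most $16\gamma\omega/q+C$ rigid links of $Z$ have $f(e)=1$.
\item[(c)] For every block, the sum of $f(e)$ over the links of $Z$ anchored in that
block is at most $C$.
\end{enumerate}

\medskip\noindent{\bf Claim 2:}
Every clique $K\subseteq S_j$ satisfies
\[
 |K|\le(1+16\gamma)\frac\omega q+\frac{16(C+2)\,\omega}{L}+2C .
\]

Choose a window $Z$ of strip $j$ containing $K$, and put
\[
 A=\{u\in Z: u\prec v\mbox{ for some }v\in K\},\qquad
 B=\{v\in Z: u\prec v\mbox{ for some }u\in Z\setminus A\}.
\]
The sets $A$, $B$ and $K$ are pairwise disjoint, because $A$ is downward closed in
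$Z$ and $K$ is an antichain.
For a link $e=(u,v)$ of $Z$, let $\phi(e)=[v\notin B]$ if $e$ is anchored at $v$,
and $\phi(e)=[u\in A]$ otherwise. Since $u\notin A$ implies $v\in B$, we always have
\[
 [v\notin B]\le\phi(e)\le[u\in A].
\]
For $v\in Z$, let $\phi^-(v)$ be the value of $\phi$ on its incoming link in $Z$, or
$1$ if there is none. Let $\phi^+(v)$ be the value on its outgoing link in $Z$, or
$0$ if there is none. Then
\[
 \phi^-(v)-\phi^+(v)\ \ge\ [v\notin B]-[v\in A]\ \ge\ [v\in K].
\]
Summing over $v\in S_j\cap Z$ and using (a), we get
\[
 |K|\le\frac\omega q+C+\sum_e\phi(e)f(e),
\]
where $e$ ranges over the links of $Z$. The contribution of the rigid links is
bounded by (b).

Next consider the vertices of one sequence that lie in $Z$. By Claim 1, those
outside $B$ are consecutive if it is a left sequence, and those outside $A$ are
consecutive if it is a right sequence. Hence, in all but at most two blocks of the
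sequence, $\phi$ is constant on the links anchored in the block.
Each such block contributes at most $C$, by (c). An exceptional block contributes at
most $L$, since a vertex anchors at most one link of the strip.
So a sequence contributes at most $(C+2)L$. At most $16\omega/L^2$ sequences meet
$Z$, and Claim 2 follows.

\medskip
Finally, $g/q\le1+2/\sqrt3+1/q$. Multiplying the bound of Claim 2 by $g$, and
choosing $q$, $\gamma$ and $L$ in this order, proves the theorem.
\end{proof}

\section{Lower bounds}

Both constructions start from a fixed set of {\em sites} in the plane and replace
each site by a tiny {\em cluster} of points. Every cluster is a clique.
Edges between clusters occur only when their sites are at distance exactly $1$, and
then they depend on the positions within the clusters.

\subsection{The ratio $\chi/\omega$ can exceed $3/2$}

We arrange six rhombi and a triangle in a ring. The rhombi play much the same role
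as in the Moser spindle.

\begin{theorem}\label{th:lower}
For every $N\ge1$ there is a unit disk graph with $40N+13$ vertices, $\alpha\le13$
and $2N+1\le\omega\le2N+2$. In particular, $\chi\ge\chi_f\ge\frac{20}{13}\omega-3$.
\end{theorem}

\begin{proof}
In this proof, two points are adjacent when their distance is strictly less than $1$.

\medskip\noindent{\bf The sites.}
By continuity, there are angles $0<\psi<\varphi<30^\circ$ with
$\sin\varphi=\sqrt3\sin\psi$ and $6\varphi+\psi=180^\circ$.
We have $\varphi>180^\circ/7$. Also $\varphi<2\psi$, since $\sin2\psi>\sqrt3\sin\psi$.
On the circle of radius $R=\sqrt3/(2\sin\varphi)>\sqrt3$ about the origin, let $y_i$
be the point at polar angle $2i\varphi$, for $0\le i\le6$.
Then $|y_i-y_{i-1}|=\sqrt3$ and $|y_6-y_0|=1$.

For $1\le i\le6$, let $u_i$ and $v_i$ be the two points at distance $1$ from both
$y_{i-1}$ and $y_i$. They satisfy $|u_i-v_i|=1$.
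Let $z$ be the point outside the circle at distance $1$ from $y_6$ and $y_0$.
These $20$ sites span the $13$ unit triangles $u_iv_iy_{i-1}$, $u_iv_iy_i$ and
$y_6y_0z$. Each site belongs to at most two of them.

We check that two sites not in a common triangle are more than $1$ apart.
The sites $u_i,v_i$ have polar angle $(2i-1)\varphi$, and $z$ has polar angle $-\psi$.
Every site is at distance at least $R\cos\varphi-\frac12$ from the origin.
So two sites with an angular separation of at least $2\varphi$ are at distance at least
\[
 2\left(R\cos\varphi-\tfrac12\right)\sin\varphi=2\cos(\varphi+30^\circ)>1 .
\]
As $2\psi>\varphi$, the only pairs left to check consist of $z$ and one of
$u_1,v_1,u_6,v_6$. Their angular separation is $\varphi+\psi$, which lies between
$30^\circ$ and $60^\circ$. Since $|z|=R\cos\psi+\sqrt3/2>2$, their distance is at
least $|z|\sin(\varphi+\psi)>1$.

\medskip\noindent{\bf The clusters.}
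Call the six rhombi and the triangle $y_6y_0z$ {\em bodies}. Each body has two sites
on the circle. Its {\em center} $c$ is the intersection of the tangents at these two
sites, and $\rho$ denotes their common distance from $c$.
The center of a rhombus lies on the line $u_iv_i$, at distance
$\frac{\sqrt3}2\tan\varphi<\frac12$ from the midpoint of $u_iv_i$. So it is strictly
between $u_i$ and $v_i$. The center of $y_6y_0z$ is interior to that triangle, since
$\frac12\tan\psi<\frac{\sqrt3}2$.

Let $\delta>0$ be sufficiently small in terms of $N$.
The cluster of $u_i$, $v_i$ or $z$ consists of the images of the site under rotation
about the center of its body through the angles $t\delta/\rho$, for integers $t$ with
$|t|\le N$. The cluster of $y_i$ consists of the points $y_i+t\delta y_i/R$, for
$t\in\mathbb Z+\frac12$ with $|t|<N$. We call $t$ the {\em parameter} of a point.
There are $13(2N+1)+7\cdot2N=40N+13$ points.

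Fix one body. If $y_i$ is one of its sites, then $y_i-c$ is tangent to the circle,
so rotation about $c$ moves $y_i$ radially to first order. While considering this
body, we may reverse the signs of the parameters in the cluster of $y_i$.
Then every point of the body with parameter $t$ is within $O(\delta^2)$ of the image
of its site under the counterclockwise rotation through $t\delta/\rho$.
The law of cosines at $c$ now gives two rules.
\begin{enumerate}
\item[(i)] Points of the clusters $u_i$ and $v_i$ are nonadjacent exactly when their
parameters are equal. (These points are exact rotations.)
\item[(ii)] Let $p,p'$ be two other sites of the body at distance $1$. Suppose that,
seen from $c$, the site $p'$ is counterclockwise from $p$ by less than $180^\circ$.
Then points of their clusters with parameters $t$ and $t'$ are adjacent if $t'<t$,
and nonadjacent if $t'>t$.
\end{enumerate}

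\medskip\noindent{\bf Independent sets.}
Consider a triangle $u_iyv_i$, whose sites we may assume to occur in this
counterclockwise order around $c$. Three independent points, one from each cluster,
would have parameters $t_u<t_y<t_v$ by (ii) and $t_u=t_v$ by (i).
In the triangle $y_6y_0z$, the parameters of three such points would be
nondecreasing around the triangle, hence equal. This is impossible, as one is an
integer and the others are not.
So an independent set misses a cluster in each of the $13$ triangles.
It therefore misses at least $7$ clusters, and $\alpha\le13$.

\medskip\noindent{\bf Cliques.}
A clique lies within the clusters of one triangle. Take first $u_iyv_i$ as above.
If the clique avoids the cluster of $y$, it has at most $2N+1$ points by (i).
Otherwise, let $s$ and $s'$ be its least and greatest parameters in that cluster.
By (ii), its parameters at $u_i$ exceed $s'$, and those at $v_i$ are below $s$.
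Its size is then at most
\[
 (s'-s+1)+(N-s'+\tfrac12)+(N+s+\tfrac12)=2N+2 .
\]
In $y_6y_0z$, a clique cannot meet all three clusters, because the parameters would
be nonincreasing around the triangle. If it meets two clusters, its parameters in
one are at most its parameters in the other, so it has at most $2N+1$ points.
Thus $\omega\le2N+2$. The cluster of $z$ shows that $\omega\ge2N+1$.
The last assertion of the theorem follows from $\chi_f\ge(40N+13)/13$.
\end{proof}

\subsection{Asymptotic hardness of approximation}

An instance of three-dimensional matching consists of disjoint sets $X_1,X_2,X_3$,
each of size $N$, and $k$ triples from $X_1\times X_2\times X_3$.
A matching is a set of disjoint triples. We assume that every element occurs in some
triple. We use the following result of Petrank.

\begin{theorem}[\cite{Pet94}]\label{th:petrank}
There are constants $B$ and $\gamma>0$ for which the following problem is NP-hard.
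Given an instance in which each element occurs in at most $B$ triples, distinguish
the case that there is a matching of size $N$ from the case that every matching has
size at most $(1-\gamma)N$.
\end{theorem}

\begin{theorem}\label{th:hard}
\mbox{}
\begin{enumerate}
\item[(a)] There is a constant $c>0$ such that, unless ${\bf P}={\bf NP}$, no
polynomial time algorithm colors all unit disk graphs with at most $(1+c)\chi+O(1)$
colors. This holds even if the points are given and lie in a fixed bounded region.
\item[(b)] There are unit disk graphs with $\chi_f$ arbitrarily large and
$\chi\ge(1+\frac1{448})\chi_f$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take an instance of three-dimensional matching. Number its triples $1,\dots,k$ and
the elements of each $X_i$ by $1,\dots,N$. Consider the boundaries of the five
rectangles
\[
 P=[0,14]\times[2,4],\qquad Q=[0,14]\times[6,8],\qquad
 R_i=[4i-2,4i]\times[0,10]\quad(i=1,2,3),
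\]
each oriented counterclockwise. The sites are the $112$ integer points on these
boundaries. A site lies on at most one horizontal side and at most one vertical side.
All corners have even coordinates, so two sites at distance $1$ are consecutive on a
side. All other pairs of sites are at least $\sqrt2$ apart.

Each cluster has $k$ points. A point carries one integer label for each boundary
through its site, as follows.
\begin{itemize}
\item A site not on $Q$ has one point for each triple $\tau=(x_1,x_2,x_3)$.
Its label for $P$ is $\tau$ and its label for $R_i$ is $x_i$, whenever these
boundaries contain the site.
\item A site on $Q$ alone has $N$ points labeled $1$ and $k-N$ points labeled $0$.
\item A site on both $Q$ and $R_i$ has, for each $x\in X_i$, as many points with
$R_i$-label $x$ as there are triples containing $x$. One of these points has
$Q$-label $1$ and the others have $Q$-label $0$.
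\end{itemize}
Let $\delta=1/(20k^2)$. To place a point, start at its site. For each side through
the site, move in the direction of that side by $\delta$ times the label for its
rectangle. Two points are adjacent if their distance is at most $1-\delta/2$.

Let site $p'$ follow site $p$ on a side, and take points of their clusters with
labels $t'$ and $t$ for that rectangle. Their separation is $1+\delta(t'-t)$ along
the side and at most $2k\delta$ across it. As
$(1-\delta)^2+4k^2\delta^2\le(1-\delta/2)^2$, they are adjacent exactly when $t'<t$.
There are no other edges between clusters.

Hence a set with one point from every cluster is independent exactly when its labels
are constant along each of the five boundaries. Call such a set {\em full}.
A full set has a type $(\tau,\beta)$, given by its labels on $P$ and $Q$.
The crossings of $P$ with $R_i$ force its label on $R_i$ to be the $i$th element of
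$\tau$.

Suppose that there is a matching of size $N$. Let $\beta(\tau)=1$ for its triples,
and $\beta(\tau)=0$ for the others. At every site, the $k$ types $(\tau,\beta(\tau))$
require each combination of labels exactly as often as it occurs. So the points split
into $k$ full sets, and $\chi=k$.

Conversely, take a coloring with $k+g$ colors. Each cluster misses $g$ colors, so at
least $k-112g$ color classes are full. At most $k-N$ of these have $\beta=0$.
The triples of those with $\beta=1$ are disjoint, because a crossing of $Q$ and $R_i$
has only one point with $Q$-label $1$ for each element. Thus
\begin{equation}\label{eq:sound}
 \mbox{there is a matching of size at least }N-112(\chi-k).
\end{equation}
For the instances of Theorem~\ref{th:petrank} we have $k\le BN$. So it is NP-hard to
distinguish $\chi=k$ from $\chi\ge(1+\gamma/(112B))k$. Instances with bounded $k$ can
be solved directly, and (a) follows with $c=\gamma/(224B)$.

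For (b), let $N$ be even. Take $N/2$ disjoint copies of the instance whose triples
are the four vectors of $\{0,1\}^3$ with even sum. Then $k=2N$, and each element is
in two triples. Any two triples of one copy meet, so matchings have size at most
$N/2$. By (\ref{eq:sound}), $\chi\ge k+k/448$.
On the other hand, give each of the $2k$ types $(\tau,\beta)$ weight $1/2$, spread
evenly over the full sets of that type. This covers every point with weight exactly
$1$, so $\chi_f=k$.
\end{proof}

\section{Concluding remarks}

We have not determined the optimal constants. Assuming ${\bf P}\ne{\bf NP}$, the best
possible performance guarantee for coloring unit disk graphs lies between $4/3$ and
$7/4$. Under the same assumption, the best asymptotic guarantee is greater than $1$
and at most $1+\ln2$. The upper limit of $\chi/\omega$ as $\omega\to\infty$,
previously known to lie in $[3/2,\,3]$, lies in $[20/13,\ 1+2/\sqrt3\,]$.
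Any further decrease of the upper end would also improve the bound of \cite{GM01} on
$\chi_f/\omega$.

Our additive constants come from Ramsey-type theorems and are very large, as are the
exponents in the running times. In particular, Theorem~\ref{th:strip} improves on
$3\omega-2$ only for large $\omega$. It would be interesting to have a heuristic as
simple as that of \cite{MBH95} with a performance guarantee below $2$.

\end{document}
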